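# Rational singularities need not be BCM-rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ma and Schwede conjectured that, in characteristic zero, the top local cohomology of a rational singularity injects into that of every big Cohen–Macaulay algebra. We disprove this in every dimension at least three and prove it in dimension two. A Gorenstein singularity has this property exactly when it is regular or compound Du Val. We also show that two big Cohen–Macaulay algebras in characteristic zero need not map to a common one, and we answer a question of Dietz and R.G. on seeds.

## 1. Introduction

Throughout, $k$ is a field of characteristic zero, and $(R,\mathfrak m)$ is an excellent local $\mathbb Q$-algebra of dimension $d\ge2$ with a dualizing complex.

An $R$-algebra $B$ is *big Cohen–Macaulay* (big CM) if $\mathfrak mB\ne B$ and every system of parameters of $R$ is a regular sequence on $B$. A *seed* is an $R$-algebra that maps to a big CM algebra. The ring $R$ is *BCM-rational* if it is Cohen–Macaulay and $H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(B)$ is injective for every big CM algebra $B$.

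**Conjecture** (Ma–Schwede [MS, Conjecture 3.9]). *A local ring essentially of finite type over $k$ is BCM-rational if and only if it has rational singularities.*

### Previous results

Ma and Schwede proved that BCM-rational rings have rational singularities [MS, Proposition 3.7]. They also proved that in characteristic $p$, BCM-rational means $F$-rational. Schwede [Sw] recently strengthened the first result to a factorization in the derived category.

For the converse, Schoutens [Sc] proved the injectivity for his canonical big CM algebra, which is an ultraproduct of rings of positive characteristic. Yamaguchi [Ya] extended this to other such ultraproducts and to multiplier ideals.

Over a complete local domain of characteristic $p$, Dietz [Di] proved that seeds are stable under tensor products, integral extensions and killing nilpotents. There are analogues for perfectoid big CM algebras [MS]. In characteristic zero there are analogues for *rational seeds*, which are those arising from characteristic $p$ by ultraproducts [DR]. Dietz and R.G. asked whether there are seeds that are not rational seeds [DR, Question 2.7].

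### New results

For normal $R$, a *resolution* will mean a projective birational map $\pi:Y\to\operatorname{Spec}R$ such that $Y$ is regular, $\mathfrak m\mathcal O_Y=\mathcal O_Y(-Z)$ is invertible, and $E=Z_{\rm red}$ has simple normal crossings. Resolutions exist by Hironaka's theorem. Consider the condition

$$H^0(Z,\mathcal O_Z)\text{ is a field.}\tag{$*$}$$

It holds at the vertex of any normal standard graded $k$-algebra $G$, and also after completion. Indeed, take for $Y$ the total space of $\mathcal O(-1)$ over a resolution of $\operatorname{Proj}G$. Then $Z$ is the zero section, which is integral.

**Theorem A.** *Suppose $R$ is normal and satisfies $(*)$. Then there is a big CM algebra $B$ such that $\overline{\mathfrak m^2}\,B\subseteq JB$ for every parameter ideal $J$ that is a reduction of $\mathfrak m$.*

*In particular, for every $d\ge3$, the rational singularity $x_0^3+\dots+x_d^3=0$ is not BCM-rational.*

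The Briançon–Skoda theorem would give the exponent $d$ here, in place of $2$.

**Theorem B.** *Consider the following conditions.*

1. *$R$ is BCM-rational.*
2. *$R$ is normal and Cohen–Macaulay, and $H^0(Y,\omega_Y(-(d-2)Z))=\omega_R$.*
3. *There is a regular sequence $h_1,\dots,h_{d-2}\in\mathfrak m$ such that $R/(h_1,\dots,h_{d-2})$ has rational singularities.*

*Then $(2)\Rightarrow(3)\Rightarrow(1)$. All three are equivalent if $d=2$, if $R$ is Gorenstein, or if $R$ is normal and satisfies $(*)$.*

Condition (2) says that the pair $(R,\mathfrak m^{d-2})$ is rational in the sense of [ST]. For Gorenstein $R$, condition (3) says that $R$ is regular or *compound Du Val*, meaning that some surface section is a rational double point. Thus no Gorenstein singularity of multiplicity at least three is BCM-rational. We do not decide whether $(1)\Rightarrow(2)$ holds for all non-Gorenstein rings.

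**Theorem C.**

*(a) Let $d\ge3$, and let $R$ be the third Veronese subring of $P=k[[x_1,\dots,x_d]]$. There is a big CM $R$-algebra $B$ such that $B\otimes_RP$ is not a seed. Hence the big CM algebras $B$ and $P$ map to no common one, and a module-finite extension of a seed need not be a seed. Moreover, $B$ is not a rational seed.*

*(b) Let $R=k[[x,y,z]]$ and $g=x^2y^2z^2-ux^3-vy^3-wz^3$. Then $R[u,v,w]/(g^2)$ is a seed, but $R[u,v,w]/(g)$ is not.*

### Method

The plan comes from R.G. [RG, §5], who builds on Hochster's modifications. She interleaves modifications that force prescribed containments with modifications that make parameters regular. One invariant, phantomness, survives both kinds and keeps $1$ out of $\mathfrak mB$. She then characterizes regular rings by the triviality of all Dietz closures.

We carry out this plan for algebras, with a new invariant. Both kinds of modification become a single operation: adjoining a variable to a differential graded (dg) algebra, as in the work of Tate and Sullivan [Su]. The invariant is a vanishing range for the cohomology of an associated graded algebra. We start from the dg algebra of a resolution, whose Cohen–Macaulay property was observed by Roberts; see [IMSW].

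## 2. Modifying filtered dg algebras

Let $U=\operatorname{Spec}R\setminus\{\mathfrak m\}$. A *filtered algebra* is a graded-commutative dg $R$-algebra $C=\bigoplus_{i\ge0}C^i$, with differential $\partial$ of degree $+1$, together with a decreasing exhaustive filtration by $R$-subcomplexes $F^j=F^jC$, $j\in\mathbb Z$. We require
$$1\in F^0,\qquad \mathfrak m\cdot1\subseteq F^1,\qquad F^aF^b\subseteq F^{a+b}.$$
Put $H^{i,j}(C)=H^i(F^j/F^{j+1})$. We call $i$ the degree and $j$ the weight.

**Definition.** A filtered algebra $C$ is *admissible* if:

- **(A1)** $\mathbf R\Gamma_{\mathfrak m}(C)=0$.
- **(A2)** $H^{0,0}(C)$ is a field.
- **(A3)** $H^{i,j}(C)=0$ whenever $i\le d-2$, $i+j\le0$ and $(i,j)\ne(0,0)$.

A class in $H^i(C)$ is *removable* if $i\ge1$ and it is represented by a cocycle in $F^{1-i}C$.

**Lemma 2.1.** *Let $C$ be admissible and let $\xi\in H^i(C)$ be removable. There is a map of filtered algebras $C\to C'$ that kills $\xi$, with $C'$ admissible.*

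*Proof.* If $\xi$ has a representative $\alpha\in F^{2-i}$, choose one and put $j=2-i$. Otherwise choose a representative $\alpha\in F^{1-i}$ and put $j=1-i$. Write $\bar\alpha$ for the image of $\alpha$ in $F^j/F^{j+1}$. In the second case $[\bar\alpha]\ne0$ in $H^{i,j}(C)$, since otherwise $\xi$ would lift to $H^i(F^{j+1})$.

Let $C'=C[T]$, where $T$ is a free graded-commutative variable of degree $i-1$ and $\partial T=\alpha$. Thus $T^2=0$ if $i-1$ is odd. Give $T$ weight $j$, so that
$$F^bC'=\bigoplus_rT^rF^{b-rj}C.$$
Then $\operatorname{gr}C'=(\operatorname{gr}C)[T]$, with $\partial T=\bar\alpha$. Filtering $C'$ by degree in $T$ gives quotients that are shifts of $C$, so (A1) holds for $C'$.

We claim that $H^{a,b}(C)\to H^{a,b}(C')$ is surjective when $a\le d-2$ and $a+b\le0$. Let
$$u=T^rc_r+\dots+Tc_1+c_0,\qquad r\ge1,$$
be a cocycle of $\operatorname{gr}C'$ of bidegree $(a,b)$. It suffices to lower $r$ by subtracting a coboundary.

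The leading coefficient $c_r$ is a cocycle of bidegree $(a',b')=(a-r(i-1),\,b-rj)$. Here
$$a'\le d-2,\qquad a'+b'=a+b-r(i+j-1)\le0.$$
If $(a',b')\ne(0,0)$, then $c_r=\partial c$ for some $c$, by (A3). Subtracting $\pm\partial(T^rc)$ lowers $r$.

If $(a',b')=(0,0)$, then $i+j=1$, so $[\bar\alpha]\ne0$. The coefficient of $T^{r-1}$ in $\partial u=0$ gives
$$r\,\bar\alpha\,c_r\pm\partial c_{r-1}=0.$$
Since $r$ is invertible and $c_r$ lies in the field $H^{0,0}(C)$, this forces $c_r=0$. The claim follows.

The claim gives (A3). It also gives (A2): there are no coboundaries in degree zero, so the surjection $H^{0,0}(C)\to H^{0,0}(C')$ is injective. ∎

For admissible $C$, put $B_0=H^0(C)$. By (A1), $C\simeq\mathbf R\Gamma(U,C)$. The inclusion $B_0\subseteq C$ therefore induces a natural $B_0$-linear map
$$\theta_C:H^d_{\mathfrak m}(B_0)=H^{d-1}(U,\widetilde{B_0})\longrightarrow H^{d-1}(C).$$

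**Proposition 2.2.** *Let $C$ be admissible. There is a map from $B_0$ to a big CM $R$-algebra $B$ that kills every $\eta\in H^d_{\mathfrak m}(B_0)$ for which $\theta_C(\eta)$ is removable.*

*Proof.* Admissibility is preserved by filtered direct limits, and maps of filtered algebras preserve removability. Well-order the removable classes of $C$ and kill them in turn by Lemma 2.1, taking direct limits at limit ordinals. Repeat this whole process countably many times. We obtain $C\to C_\infty$, where $C_\infty$ is admissible and has no nonzero removable class. Put $B_\infty=H^0(C_\infty)$.

*Vanishing of local cohomology.* Let $1\le i\le d-2$. By (A3), the map $H^i(F^{j+1}C_\infty)\to H^i(F^jC_\infty)$ is surjective for $j\le-i$. Since the filtration is exhaustive, every class in $H^i(C_\infty)$ is removable, and hence zero.

The complex $Q=C_\infty/B_\infty$ therefore has cohomology only in degrees $\ge d-1$. By (A1),
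$$\mathbf R\Gamma_{\mathfrak m}(B_\infty)\simeq\mathbf R\Gamma_{\mathfrak m}(Q)[-1].$$
Thus $H^i_{\mathfrak m}(B_\infty)=0$ for $i<d$. Also $H^{d-2}(U,Q)=0$, so $\theta_{C_\infty}$ is injective. By naturality, each $\eta$ in the statement dies in $H^d_{\mathfrak m}(B_\infty)$.

*Nontriviality.* Since $H^{0,j}(C_\infty)=0$ for $j<0$, we have $B_\infty\subseteq F^0$. Hence $\mathfrak mB_\infty\subseteq F^1$. By (A2), $1\notin F^1$, so $\mathfrak mB_\infty\ne B_\infty$.

*Completion.* For any system of parameters $\mathbf x$, the Koszul complex $K(\mathbf x;B_\infty)$ is quasi-isomorphic to $K(\mathbf x;R)\otimes\mathbf R\Gamma_{\mathfrak m}(B_\infty)$. It therefore has no higher homology, so $\mathbf x$ is quasi-regular on $B_\infty$ [St, Tag 062I]. A quasi-regular sequence becomes regular after completion along the ideal it generates [BH, Theorem 8.5.1]. We may thus take for $B$ the $\mathfrak m$-adic completion of $B_\infty$. ∎

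## 3. Killing local cohomology

Let $R$ be normal and let $Y$ be a resolution. Call an effective divisor $D$ *anti-nef* if its support is $E$ and $-D$ has nonnegative degree on every curve in $E$. For example, $Z$ is anti-nef.

For such $D$ and rational $t\ge0$, relative Kawamata–Viehweg vanishing [Mu, Theorem A] and duality give
$$H^i(Y,\omega_Y(-\lfloor tD\rfloor))=0\ \ (i>0),\qquad H^i_E(Y,\mathcal O_Y(\lfloor tD\rfloor))=0\ \ (i<d).\tag{V}$$

**Theorem 3.1.** *Let $D$ be anti-nef, and suppose that $H^0(\mathcal O_D)$ is a field. Then there is a big CM algebra $B$ such that $H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(B)$ kills the kernel of*
$$H^d_{\mathfrak m}(R)\longrightarrow H^d_E(Y,\mathcal O_Y((d-2)D)).\tag{1}$$

*Proof.* We use the Thom–Whitney construction [NA, §§2–3]. Fix a finite affine open cover $(V_a)$ of $Y$. For a nonempty set $I$ of indices, put $V_I=\bigcap_{a\in I}V_a$. Let $\Omega_I$ be the dg $\mathbb Q$-algebra of polynomial differential forms on the simplex with vertex set $I$. For a quasi-coherent sheaf $\mathcal F$, let
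$$TW(\mathcal F)\subseteq\prod_I\Omega_I\otimes_{\mathbb Q}\mathcal F(V_I)$$
be the complex of families compatible with restriction to faces.

The functor $TW$ is exact and commutes with increasing unions. Integration gives a natural quasi-isomorphism from $TW(\mathcal F)$ to the Čech complex. Multiplication of forms makes $TW$ of a sheaf of commutative algebras a graded-commutative dg algebra.

Let $\mathcal K=\bigcup_j\mathcal O_Y(-jD)$ be the direct image of $\mathcal O_{Y\setminus E}$. Put
$$C=TW(\mathcal K),\qquad F^jC=TW(\mathcal O_Y(-jD)).$$
The image of $\mathfrak m$ in the field $H^0(\mathcal O_D)$ is nilpotent, hence zero. So $\mathfrak m\cdot1\subseteq F^1$, and $C$ is a filtered algebra.

We have $C\simeq\mathbf R\Gamma(Y\setminus E,\mathcal O)$, which gives (A1). Also
$$H^{i,j}(C)=H^i(\mathcal O_D(-jD)),$$
which gives (A2). For $j\le-1$ and $i\le d-2$, the outer terms of the exact sequence
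$$H^i_E(Y,\mathcal O_Y(-jD))\to H^i(\mathcal O_D(-jD))\to H^{i+1}_E(Y,\mathcal O_Y(-(j+1)D))$$
vanish by (V). This gives (A3).

Here $H^0(C)=R$, and $\theta_C$ is the pullback $H^{d-1}(U,\mathcal O)\to H^{d-1}(Y\setminus E,\mathcal O)$. By the long exact sequence of cohomology with supports, $\eta$ lies in the kernel of (1) exactly when $\theta_C(\eta)$ comes from
$$H^{d-1}(Y,\mathcal O_Y((d-2)D))=H^{d-1}(F^{2-d}C).$$
This says that $\theta_C(\eta)$ is removable. Apply Proposition 2.2. ∎

**Proof of Theorem A.** Take $B$ from Theorem 3.1 with $D=Z$. Let $J=(x_1,\dots,x_d)$ be a reduction of $\mathfrak m$, and let $z\in\overline{\mathfrak m^2}$.

The open sets $Y_i$ on which $x_i$ generates $\mathcal O_Y(-Z)$ cover $Y$, and $z$ is a section of $\mathcal O_Y(-2Z)$. So $z/(x_1\cdots x_d)$ is a top-degree Čech cocycle of $\mathcal O_Y((d-2)Z)$ for this cover. Its restriction to $Y\setminus E$ represents the pullback of
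$$\eta=\Big[\frac{z}{x_1\cdots x_d}\Big]\in H^d_{\mathfrak m}(R).$$
Thus $\eta$ lies in the kernel of (1), and it dies in $H^d_{\mathfrak m}(B)$. Since $x_1,\dots,x_d$ is regular on $B$, the map $B/JB\to H^d_{\mathfrak m}(B)$ is injective. Hence $z\in JB$.

Now let $R$ be the local ring at the origin of $x_0^3+\dots+x_d^3=0$, with $d\ge3$. Blowing up the origin gives a resolution with discrepancy $d-3\ge0$, so $R$ has rational singularities. The ideal $J=(x_1,\dots,x_d)$ is a reduction of $\mathfrak m$, and $x_0^2\notin J$. Therefore $[x_0^2/(x_1\cdots x_d)]$ is nonzero in $H^d_{\mathfrak m}(R)$ and zero in $H^d_{\mathfrak m}(B)$. ∎

## 4. Surfaces

The next proof adapts Brenner's method for graded rings [Br], which shows that a torsor is affine by using an ample vector bundle.

**Theorem 4.1.** *Let $R$ be normal of dimension two. If $\eta\in H^2_{\mathfrak m}(R)=H^1(U,\mathcal O_U)$ does not come from $H^1(Y,\mathcal O_Y)$, then $\eta$ is nonzero in $H^2_{\mathfrak m}(B)$ for every big CM algebra $B$. In particular, rational surface singularities are BCM-rational.*

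*Proof.* Let $X\to U$ be the $\mathbb G_a$-torsor with class $\eta$. It suffices to prove that $X$ is affine. Indeed, suppose $\eta$ dies on $U_B=U\times_R\operatorname{Spec}B$. Then the affine morphism $U_B\to U$ lifts to a morphism $U_B\to X$, which is again affine. So $U_B$ is affine and $H^2_{\mathfrak m}(B)=0$. This is impossible for a big CM algebra.

*Step 1: choosing a curve.* Here $Y\setminus E=U$. By negative definiteness, there is an effective $\mathbb Q$-divisor $D$ with support $E$ and $D\cdot E_i<0$ for every component $E_i$. There is a least $t>0$ such that $\eta$ lifts to $H^1(Y,\mathcal O_Y(\lfloor tD\rfloor))$. It is rational, and we rescale $D$ so that $t=1$.

Slightly lowering all the integer coefficients of $D$ destroys the existence of a lift. Lower them one at a time, keeping all $D\cdot E_i$ negative, and stop just before this happens. We obtain a component $E_0$, with integer coefficient in $D$, such that $\eta$ lifts to a class
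$$\tilde\eta\in H^1(Y,\mathcal O_Y(\lfloor D\rfloor))$$
but does not lift to $H^1(Y,\mathcal O_Y(\lfloor D\rfloor-E_0))$. Hence $\tilde\eta|_{E_0}\ne0$.

*Step 2: a finite cover.* Adjoining roots of local equations gives a finite surjection $g:Y'\to Y$, with $Y'$ normal and integral, such that $D'=g^*D$ is Cartier. Let $\eta'\in H^1(Y',\mathcal O(D'))$ be the image of $\tilde\eta$.

Let $N$ be the normalization of a component of $g^{-1}(E_0)$, with induced map $f:N\to E_0$. By the normal crossing condition, $\Delta=(D-\lfloor D\rfloor)|_{E_0}$ has coefficients in $[0,1)$. The integral divisor $f^*\Delta$ is therefore at most the ramification divisor of $f$. So the normalized trace splits $\mathcal O_{E_0}\to f_*\mathcal O_N(f^*\Delta)$. It follows that $\eta'|_N\ne0$.

*Step 3: a vector bundle.* The class $\eta'$ defines an extension
$$0\to\mathcal O_{Y'}\xrightarrow{\,e\,}\mathcal V\to\mathcal O_{Y'}(-D')\to0.$$
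The bundle $\mathcal V$ is nef on every component of $g^{-1}(E)$.

It is ample on each curve $N$ from Step 2. To see this, pass to an algebraically closed ground field. In characteristic zero, a bundle on a smooth projective curve is ample if all its nonzero quotient bundles have positive degree [Ha]. The bundle $\mathcal V|_N$ has positive degree. If it had a quotient line bundle of degree $\le0$, the section $e$ would map nontrivially to it, since $-D'$ has positive degree on $N$. That map would be an isomorphism and would split the extension, contrary to Step 2.

*Step 4: affineness.* Let $\delta_i$ be the distance from $E_i$ to $E_0$ in the connected dual graph of $E$. For a small rational $\rho>0$, put $A=\sum\rho^{\delta_i}E_i$. For $i\ne0$,
$$A\cdot E_i\ge\rho^{\delta_i-1}+\rho^{\delta_i}E_i^2>0.$$

Let $p:\mathbb P(\mathcal V)\to Y'$ be the bundle of rank-one quotients, and let $\Sigma$ be the zero divisor of $e\in H^0(\mathcal O(1))$. For small rational $\varepsilon>0$, the effective divisor $\Sigma+\varepsilon p^*g^*A$ is ample on each component of the closed fibre. Over $E_0$ this follows from the openness of ampleness. Over the other components, a nef bundle is being twisted by a class of positive degree.

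Since $R$ is local, this divisor is ample on $\mathbb P(\mathcal V)$, so its complement is affine. That complement is the scheme of splittings of the extension over $g^{-1}(U)$, which is $X\times_Ug^{-1}(U)$. It is finite and surjective over $X$, so $X$ is affine by Chevalley's theorem. ∎

## 5. The classification

Suppose $R$ is Gorenstein with rational singularities. On each resolution, let $K_Y\ge0$ be the divisor of a fixed generator of $\omega_R$. Condition $(*)$ can fail for such rings, so we need to replace $Z$ by a smaller divisor.

**Lemma 5.1.** *If $K_Y\not\ge(d-2)Z$, then on some resolution there is an anti-nef divisor $D$ such that $K_Y\not\ge(d-2)D$ and $H^0(\mathcal O_D)$ is a field.*

*Proof.* Consider all pairs $(Y,D)$ with $D$ anti-nef, $D\le Z$ and $K_Y\not\ge(d-2)D$. The pair $(Y,Z)$ is one of them. Choose a pair minimizing the nonnegative integer
$$e(D)=(-D)^{d-1}\cdot D.$$
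Intersection numbers are taken over $R/\mathfrak m$ and are invariant under pullback to higher resolutions.

Since $E$ is connected, $H^0(\mathcal O_D)$ is an Artinian local ring. Suppose it contains a nonzero nilpotent $\lambda$. We will contradict minimality.

*Step 1: $\lambda$ vanishes along a critical component.* Let $a_i$ and $k_i$ be the coefficients of $E_i$ in $D$ and $K_Y$. Let $c=\min_i(k_i+1)/a_i$, attained at $E_0$. Then $0<c\le d-2$, so
$$k_0<(d-2)a_0.\tag{2}$$
Put $G=\lfloor(c-\varepsilon)D\rfloor$ for small rational $\varepsilon>0$. Then $K_Y-G$ is effective and does not contain $E_0$. By (V), $H^1(Y,\mathcal O_Y(K_Y-G-D))=0$. Hence
$$R=H^0(Y,\mathcal O_Y(K_Y-G))\longrightarrow M:=H^0(\mathcal O_D(K_Y-G))$$
is surjective.

As $D\le Z$, the module $M$ is killed by $\mathfrak m$, so it has length at most one. The nilpotent endomorphism $\lambda$ of $M$ is therefore zero. The image of $1$ generates $\mathcal O_D(K_Y-G)$ at the generic point of $E_0$. So $\lambda$ is zero in the stalk of $\mathcal O_D$ at that point.

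*Step 2: a smaller divisor.* Let $\mathcal I\subseteq\mathcal O_Y$ be the inverse image of $\lambda\mathcal O_D$. Pass to a higher resolution on which $\mathcal I$ generates an invertible ideal $\mathcal O(-D')$. We keep the letters $Y$ and $D$ for this resolution and for the pullback of $D$.

Since $\lambda$ is nilpotent, the support of $D'$ is the whole closed fibre. Since $\lambda\ne0$, the effective divisor $W=D-D'$ is nonzero. By Step 1, $D'$ has coefficient $a_0$ along the strict transform of $E_0$. So $K_Y\not\ge(d-2)D'$ by (2).

The line bundle $\mathcal O_W(-D')=\mathcal O_Y(-D')/\mathcal O_Y(-D)$ is generated by the global section $\lambda$, so it is trivial. Thus $-D'$ has degree zero on curves contained in $W$. On all other curves in the closed fibre, $-D'=-D+W$ has nonnegative degree. So $D'$ is anti-nef, and $(Y,D')$ is one of our pairs.

*Step 3: $e(D')<e(D)$.* Since $\mathcal O_W(-D')$ is trivial,
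$$e(D)-e(D')=W\cdot\sum_{i=0}^{d-1}(-D')^i(-D)^{d-1-i}=W\cdot(-D)^{d-1}.$$
As $-D$ is nef, it suffices to find a component of $W$ on which $-D$ is big.

Choose an effective divisor $A$, with support containing $E$, such that $-A$ is ample. This is possible because $Y$ is the blowup of an ideal of $R$. Let $t>0$ be minimal with $tA\ge W$. Then some component $W_0$ of $W$ does not occur in $tA-W$. On $W_0$ we have
$$-D\equiv-W=-tA+(tA-W),$$
which is ample plus effective, hence big. This contradicts minimality. ∎

**Proof of Theorem B.**

$(2)\Rightarrow(3)$. For $0\le i\le d-2$, condition (2) gives $H^0(Y,\omega_Y(-iZ))=\omega_R$. By (V) and Grothendieck duality, the natural maps
$$R\longrightarrow\mathbf R\Gamma(Y,\mathcal O_Y(iZ)),\qquad0\le i\le d-2,\tag{3}$$
are isomorphisms.

Let $h_1,\dots,h_{d-2}$ be general $\mathbb Q$-linear combinations of generators of $\mathfrak m$. Regard them as sections of the globally generated sheaf $\mathcal O_Y(-Z)$, and let $Y'$ be their zero scheme. By Bertini's theorem on the components of $E$, the scheme $Y'$ is regular of codimension $d-2$ along $E$. The same then holds everywhere, because all closed points of $Y$ lie in $E$.

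The sheaf $\mathcal O_{Y'}$ is thus resolved by a Koszul complex whose $i$-th term is a sum of copies of $\mathcal O_Y(iZ)$. The complex $K(\mathbf h;\mathcal O_Y)$ maps into it by the natural inclusions. By (3),
$$K(\mathbf h;R)\simeq\mathbf R\Gamma(Y',\mathcal O_{Y'}).$$
The left side lies in cohomological degrees $\le0$ and the right side in degrees $\ge0$. Hence $\mathbf h$ is a regular sequence, $S=R/(\mathbf h)$ equals $H^0(Y',\mathcal O_{Y'})$, and $H^1(Y',\mathcal O_{Y'})=0$.

It follows that $Y'$ is connected, hence integral, and that $S$ is a normal domain. Both have dimension two, so $Y'\to\operatorname{Spec}S$ is birational. Thus $S$ has rational singularities.

$(3)\Rightarrow(1)$. This is the deformation argument of [MS, Proposition 3.4]. The ring $R$ is Cohen–Macaulay, and the socle of $H^d_{\mathfrak m}(R)$ lies in the submodule $H^2_{\mathfrak m}(S)$, where $S=R/(\mathbf h)$. If $B$ is big CM over $R$, then $B/\mathbf hB$ is big CM over $S$. Both maps in
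$$H^2_{\mathfrak m}(S)\to H^2_{\mathfrak m}(B/\mathbf hB)\to H^d_{\mathfrak m}(B)$$
are injective: the first by Theorem 4.1, and the second because $B$ is big CM. So $H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(B)$ is injective on the socle, hence injective.

$(1)\Rightarrow(2)$ *in the stated cases.* By [MS, Proposition 3.7], $R$ has rational singularities. This settles the case $d=2$.

In general, the map displayed in Theorem 3.1 is Matlis dual to the inclusion
$$H^0(Y,\omega_Y(-(d-2)D))\subseteq\omega_R.$$
By that theorem and BCM-rationality, this inclusion is an equality whenever $D$ is anti-nef and $H^0(\mathcal O_D)$ is a field. If $(*)$ holds, take $D=Z$. If $R$ is Gorenstein, equality means $K_Y\ge(d-2)D$, so Lemma 5.1 gives $K_Y\ge(d-2)Z$. ∎

We obtain an analogue for algebras of R.G.'s characterization of regular rings. The closure $\mathrm{cl}_B$ of [RG] is trivial exactly when $R\to B$ is pure. If $R$ is Gorenstein, then $H^d_{\mathfrak m}(R)$ is the injective hull of the residue field, so purity is equivalent to the injectivity of $H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(B)$.

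**Corollary 5.2.** *Let $R$ be Gorenstein. All big CM algebra closures on $R$ are trivial if and only if $R$ is regular or compound Du Val.*

## 6. Seeds

We use two standard facts. If one system of parameters is regular on an algebra, then its completion is big CM [BH, Corollary 8.5.3]. A big CM algebra over a regular local ring is faithfully flat [HH, (6.7)].

**Proof of Theorem C(a).** The ideal $J=(x_1^3,\dots,x_d^3)$ is a reduction of the maximal ideal $\mathfrak m$ of $R$, and $(x_1x_2x_3)^2\in\mathfrak m^2$. Theorem A gives a big CM algebra $B$ with
$$(x_1x_2x_3)^2\in JB.\tag{4}$$

Suppose $B\otimes_RP$ maps to a big CM $R$-algebra. The completion of that algebra is big CM over $P$, hence faithfully flat over $P$. Then (4) gives $(x_1x_2x_3)^2\in JP$, which is false. So $B\otimes_RP$ is not a seed. It is a module-finite extension of $B$, because $R\to P$ is finite and split.

A rational seed maps to an ultraproduct of big CM algebras over positive characteristic approximations of $R$ [DR, Lemma 2.5]. Suppose $B$ did. Apply Łoś's theorem to (4), with $a_i=x_i^3$ and $s=x_1x_2x_3$. We obtain a ring of some characteristic $p>0$ containing a regular sequence $a_1,\dots,a_d$ and an element $s$ such that
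$$s^3=a_1a_2a_3,\qquad s^2\in(a_1,\dots,a_d).$$
Let $q\ge3$ be a power of $p$. Since $3(q-1)\ge2q$,
$$(a_1a_2a_3)^{q-1}=s^{3(q-1)}\in(a_1^q,\dots,a_d^q).$$
This is impossible for a regular sequence. So $B$ is not a rational seed. ∎

**Proof of Theorem C(b).** The algebra $R[u,v,w]/(g)$ is not a seed, by faithful flatness and because $x^2y^2z^2\notin(x^3,y^3,z^3)$.

Let $Y$ be the blowup of $\mathfrak m$, and let $C$ be the admissible algebra from the proof of Theorem 3.1, with $D=Z$. Then $H^{i,j}(C)=H^i(\mathbb P^2,\mathcal O(j))$. Choose a cocycle $\beta\in F^{-9}C^2$ representing the Čech class $[1/(xyz)^3]\in H^2(Y,\mathcal O_Y(9Z))$.

Put $C_1=C[\epsilon]/(\epsilon^2)$, where $\epsilon$ is a cocycle of degree $0$ and weight $6$. Put $C_2=C_1[T]$, where $T$ has degree $1$ and weight $-3$, and
$$\partial T=(x^2y^2z^2-\epsilon)\beta.$$
Thus $C_2=C_1\oplus TC_1$ as a graded module.

We check that $C_2$ is admissible. It is an iterated extension of shifts of $C$, so (A1) holds. For $j\le0$ we have $H^{0,j}(C_2)=H^{0,j}(C)$. It remains to show that $H^{1,j}(C_2)=0$ for $j\le-1$. Since $H^{1,j}(C_1)=0$ for all $j$,
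$$H^{1,j}(C_2)=\ker\big(H^{0,j+3}(C_1)\xrightarrow{\ \partial T\ }H^{2,j}(C_1)\big).$$
For $j\le-1$, the source consists of forms $f(x,y,z)$ of degree $j+3\le2$. The coefficient of $\epsilon$ in the image of $f$ is
$$-[f/(xyz)^3]\in H^2(\mathbb P^2,\mathcal O(j-6)).$$
This vanishes only if $f\in(x^3,y^3,z^3)$, that is, only if $f=0$. So $C_2$ is admissible.

The class
$$\eta=\Big[\frac{x^2y^2z^2-\epsilon}{x^3y^3z^3}\Big]\in H^3_{\mathfrak m}(H^0(C_2))$$
satisfies $\theta_{C_2}(\eta)=[\partial T]=0$. Proposition 2.2 gives a big CM algebra $B$ in which $\eta$ dies. Hence
$$x^2y^2z^2-\epsilon=ux^3+vy^3+wz^3$$
for some $u,v,w\in B$. Since $\epsilon^2=0$, this defines a map $R[u,v,w]/(g^2)\to B$. ∎

Part (b) implies that $H^3_{\mathfrak m}(R[u,v,w]/(g^2))\ne0$. That ring is an extension of two copies of $R[u,v,w]/(g)$. We therefore recover Roberts's theorem [Ro] that $H^3_{\mathfrak m}(R[u,v,w]/(g))\ne0$ in characteristic zero.
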